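\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture}{Ideal Resilience Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\rep}[1]{\langle #1\rangle}

\title{Almost Ideal Network Resilience Without Header Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In local fast rerouting, a node forwards a packet using only its target, the link on which it arrived, and the failures among the node's own links. The \emph{ideal resilience conjecture} of Chiesa et al.\ states that in every $k$-link-connected graph, such rules can be chosen to tolerate any $k-1$ link failures. The best general guarantee has been $\lfloor k/2\rfloor$ failures since 2014.

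We prove the conjecture up to a lower-order term whenever the connectivity is at least polylogarithmic in the number~$n$ of nodes. If $k\ge(2\log n)^{200}$, then every $k$-link-connected graph has deterministic rerouting rules that tolerate any $k-O(k^{199/200})$ link failures. The rules neither read the source nor modify the packet, and a randomized algorithm computes them in polynomial time. The exact bound~$k-1$ and the case of smaller connectivity remain open.

The proof simulates a packet header. A number is sent across a set of links by taking the surviving link of that rank, and it is recovered by inspecting the same links from the other side. We show that, at the price of a small fraction of the connectivity, the links of a graph can be organized either into sets on which this is possible or into expanders in which it is rarely necessary.
\end{abstract}

\section{Introduction}

Recomputing routes after a link failure takes too long for many applications. Routers therefore store their failover decisions in advance. These decisions are static and local: a router knows the target of a packet, the link on which the packet arrived (the \emph{in-port}), and which of its own links are down. The basic theoretical question is how many failures such rules can survive.

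One cannot always deliver every packet whose source is still connected to the target~\cite{FGP12}. Bentert and Schmid~\cite{BS26} recently characterized the instances in which this \emph{perfect resilience} is possible. All connected ones are planar, so dense networks need a different benchmark. The established one is \emph{ideal resilience}: a $k$-link-connected graph stays connected after $k-1$ failures, and the rules should tolerate equally many. Chiesa et al.~\cite{CGM14,CNM17} conjectured that this can always be achieved, and Bentert and Schmid single the question out as a major open problem. We next summarize what is known.

\begin{itemize}
\item The conjecture holds for $k\le 5$ and for several specific topologies, including cliques, complete bipartite graphs, and hypercubes~\cite{CGM14,CNM17}. The result for $k\le5$ extends to dynamic failures~\cite{DFS24}.
\item Every $k$-link-connected graph has rules that tolerate $\lfloor k/2\rfloor$ failures~\cite[Theorem~7]{CGM14}. To our knowledge, the factor $1/2$ has not been improved for general graphs, under any assumption on how large $k$ is compared to~$n$.
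\item Stronger models reach $k-1$. It suffices that routers can rewrite three header bits, flip coins, duplicate packets, or read the source~\cite{CGM14}. See~\cite{AF26} for recent work on the last of these models.
\item Verifying that given rules are ideally resilient is coNP-complete~\cite{BCH26}.
\end{itemize}

We now fix the model. As in~\cite{CGM14}, graphs may have parallel links. Let $G=(V,E)$ be a graph with $n\ge 2$ nodes, let $t\in V$ be the target, and let $E_v$ be the set of links at a node~$v$. A \textbf{\textit{forwarding function}} for~$v$ is a map
\[
\pi_v\colon (E_v\cup\{\bot\})\times 2^{E_v}\to E_v\cup\{\bot\}.
\]
Its arguments are the in-port, which is $\bot$ if the packet starts at~$v$, and the set of failed links at~$v$. Its value is a non-failed link, or $\bot$ if there is none. A \textbf{\textit{forwarding pattern}} consists of a forwarding function for each node other than~$t$. Together with a starting node and a set $F\subseteq E$ of failed links, it determines the walk of the packet, called the \textbf{\textit{routing}}. The pattern is \textbf{\textit{$f$-resilient}} if the routing contains~$t$ for every starting node and every $F$ with $|F|\le f$.

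\begin{conjecture}[{\cite[Conjecture~13]{CGM14}}]
Every $k$-link-connected graph has a $(k-1)$-resilient forwarding pattern for every target.
\end{conjecture}

\subsection{Our Contribution}

We close the factor-two gap between the known guarantee and the conjecture for all graphs of at least polylogarithmic connectivity. Logarithms are to base two.

\begin{maintheorem}\label{main:exist}
There is an absolute constant $C$ such that the following holds. Every $k$-link-connected graph with $n$ nodes and $k\ge(2\log n)^{200}$ has a $(k-Ck^{199/200})$-resilient forwarding pattern for every target.
\end{maintheorem}

The proof is constructive.

\begin{maintheorem}\label{main:algo}
A randomized polynomial-time algorithm computes, with probability at least~$1/2$, a forwarding pattern as in Main Theorem~\ref{main:exist}. The forwarding functions are deterministic, have descriptions of polynomial size, and can be evaluated in polynomial time.
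\end{maintheorem}

Since $k$ failures can disconnect a $k$-link-connected graph, the leading constant is optimal. In this range of~$k$, header bits, random choices, and source matching therefore improve the worst-case guarantee only by a lower-order term. Moreover, graphs that refute the conjecture by a constant factor for arbitrarily large~$k$, if they exist, must have $2^{k^{\Omega(1)}}$ nodes.

We do not prove the conjecture itself. Our bound is smaller than $k-1$, and it says nothing when $k$ is fixed and $n$ grows. The exponent~200 has not been optimized, and the construction is not meant to be practical.

\subsection{Our Methods}

The bound $\lfloor k/2\rfloor$ is obtained by trying $k$ arc-disjoint arborescences one after the other. A link can belong to two of them, once in each direction, so one failure can defeat two attempts. A small header solves this problem because it lets the packet retrace its steps. Our goal is thus to store a small amount of information in the position of the packet, in a way that is expensive to destroy.

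\paragraph{Sending a number over a group of links.}
Consider $g$ parallel links. To send a number $\sigma\le\mu$, take the $\sigma$-th surviving link. The receiver sees the same failures and recovers~$\sigma$. All $\mu$ messages get through until more than $g-\mu$ links have failed. For $\mu\ll g$, the links therefore carry a header and lose almost none of their resilience.

\paragraph{Bringing links together.}
A graph need not have parallel links. We set aside a small random fraction of the links and use them to build a \emph{line}: an ordering of the nodes with many disjoint trails between consecutive nodes (Section~\ref{sec:lines}). A trail that is reserved for one state carries this state for free. If $g$ links have their ends close together on the line, then the packet can visit these ends in turn and treat the links as parallel.

\paragraph{Links that cannot be grouped.}
The remaining links are spread out, and most of them lie in large expanders (Section~\ref{sec:pre}). An expander has enough spare room to act as a single virtual node, which we call a \emph{hub}. Entering a hub requires no decoding. Leaving it with a message is costly, and we can afford this only on a small fraction of its links. We obtain a virtual graph, the \emph{backbone}, whose links represent sets of $g$ real links and whose connectivity is almost~$k/g$.

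\paragraph{Phases.}
An adversary can also attack the trails that carry the state. We therefore split the backbone into disjoint \emph{phases} of polylogarithmic connectivity (Section~\ref{sec:structure}). Each trail and each virtual link belongs to one phase, so the packet never forgets its phase. Within a phase, it moves to nodes of increasing rank and retraces every unsuccessful attempt. We choose these attempts so that few of them leave any given hub. Whichever way a phase ends unsuccessfully, it exhibits almost its full share of the $k$ failures (Section~\ref{sec:alg}).

\subsection{Future Work}

The most immediate question is whether the dependence on~$n$ can be removed. Setting aside spare links can now be done independently of~$n$~\cite{KOY26}, but our line, our expanders, and the number of rounds in our constructions all cost factors of~$\log n$. Reaching exactly $k-1$ seems to need a further idea, since the last surviving link of a cut may be one that we have set aside. Finally, our nodes react to the status of links that they do not take. It would be interesting to obtain the same guarantee with the skipping priority lists that suffice for perfect resilience~\cite{BS26}.

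\section{Discussion and Overview of Previous Results}
\label{sec:prev}

This section states the results that we use. They concern connectivity and expansion, and all of them allow parallel links.

\subsection{Link-Connectivity}

\begin{theorem}[\cite{NW61,Tut61,NI92}]\label{thm:trees}
A $\lambda$-link-connected graph with $N$ nodes contains $\lfloor\lambda/2\rfloor$ link-disjoint spanning trees. It also contains a $\lambda$-link-connected spanning subgraph with at most $\lambda(N-1)$ links.
\end{theorem}

To \emph{split off} a node $v$ of even degree means to pair up its links, replace each pair $uv,vu'$ by a link~$uu'$, and delete $v$ and all loops.

\begin{theorem}[Lov\'asz~\cite{Lov79}]\label{thm:split}
Let $\lambda\ge2$. In a $\lambda$-link-connected graph with at least three nodes, every node of even degree can be split off so that the graph remains $\lambda$-link-connected.
\end{theorem}

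The objects in both theorems can be computed in polynomial time; see~\cite{Sch03}. We use Karger's sampling theorem in the following form. It results from the Chernoff bound and the fact that, for integral~$\alpha$, at most $N^{2\alpha}$ cuts are within a factor~$\alpha$ of the minimum.

\begin{theorem}[Karger~\cite{Kar99}]\label{thm:karger}
In a graph with $N$ nodes, keep each link independently, with a probability that may depend on the link. Suppose that every cut has expected size at least~$c$, and let $0<\eta\le1$. With probability at least $1-4N^4e^{-\eta^2c/3}$, the size of every cut is between $1-\eta$ and $1+\eta$ times its expectation.
\end{theorem}

\subsection{Expansion}

The \emph{volume} $\vol(S)$ of a node set $S$ is the sum of its degrees, and $\delta(S)$ is the set of links leaving~$S$. The \emph{conductance} of a cut is $|\delta(S)|/\min\{\vol(S),\vol(\overline S)\}$. The conductance of a graph is the minimum over its cuts. We need the algorithmic version of Cheeger's inequality.

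\begin{theorem}[\cite{SJ89,KVV04}]\label{thm:cheeger}
Given a graph of conductance $\Phi$ without isolated nodes, a cut of conductance at most $3\sqrt{\Phi}$ can be found in polynomial time.
\end{theorem}

Two further tools are known in substance: expander decomposition~\cite{KVV04} and link-disjoint routing in expanders of large minimum degree~\cite{BHHS25}. We prove the versions we need in Section~\ref{sec:lines}. Our use of expanders to dispose of links without many parallels is inspired by Kawarabayashi and Thorup~\cite{KT19}. Sending a packet back along a path after a failure is a standard device in fast rerouting~\cite{CGM14}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and Parameters}

Graphs have no loops. A \textbf{\textit{trail}} is a walk that repeats no link. An \textbf{\textit{end}} is a link together with one of its two endpoints, and this endpoint is the node of the end. We write $[a]=\{1,\dots,a\}$.

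For the rest of the paper, fix $G$, $t$, and $k\ge(2\log n)^{200}$. By Theorem~\ref{thm:trees}, we may ignore links so that $|E|\le kn$. Let
\[
L=\lfloor k^{1/200}\rfloor\qquad\text{and}\qquad\eps=1/L .
\]
We assume throughout that $L$ exceeds a sufficiently large absolute constant. For smaller~$L$, the main theorems are vacuous once $C$ is large enough. In particular,
\[
k\ge L^{200}\qquad\text{and}\qquad 2kn\le 2^L .
\]
Table~\ref{tab:par} lists the remaining parameters.

\begin{table}[h]
\centering
\begin{tabular}{l l}
$g=L^3$ & links in a group or spoke\\
$\mu=20L^2$ & messages per channel and direction\\
$r=L^4$ & connectivity of a phase\\
$w=rg=L^7$ & trails in a ride\\
$s=\lfloor k/L^{32}\rfloor$ & ends in a cell\\
$q=L^{58}$ & number of types
\end{tabular}
\caption{The parameters of the construction. The terms are defined where they are first used.}
\label{tab:par}
\end{table}

An event is \textbf{\textit{very likely}} if it fails with probability at most~$2^{-5L}$. The construction relies on fewer than $2^{3L}$ such events. Once we have shown that an event is very likely, we assume that it has occurred. Theorem~\ref{thm:karger} gives the following.

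\begin{corollary}\label{cor:sample}
If $N\le2^L$ and $\eta^2c\ge30L$, then the conclusion of Theorem~\ref{thm:karger} fails with probability at most~$2^{-10L}$.
\end{corollary}

\subsection{Programs}

It is easier to describe a packet that has a state than to write down forwarding functions. We therefore define a restricted kind of stateful routing that can be simulated without a header.

A \textbf{\textit{program}} has finitely many \textbf{\textit{states}}, each located at a node of~$G$. Every node has a start state. The program also has a set of \textbf{\textit{rides}}. A ride consists of
\begin{itemize}
\item a list of $w$ trails from an origin $u$ to a destination $u'\ne u$,
\item a target state located at~$u'$, and
\item a fallback state located at~$u$.
\end{itemize}
All trails of all rides are pairwise link-disjoint. A link that lies on no ride may have, for each of its two directions, one \textbf{\textit{arrival state}}, located at the node that is entered.

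In a state located at~$u$, the program takes one of the following actions. The choice depends only on the state and on the failed links at~$u$.
\begin{enumerate}
\item It stops, or it switches to another state located at~$u$.
\item It crosses a non-failed link and continues in the arrival state for this link and direction.
\item It takes a ride with origin~$u$. If some trail of the ride contains no failed link, it continues in the target state. Otherwise the ride \emph{fails}, and it continues in the fallback state.
\end{enumerate}
A starting node and a set of failed links determine the \textbf{\textit{run}} of the program. Whenever we prescribe a ride from a node to itself below, we mean a switch.

\begin{lemma}\label{lem:compile}
For every program, there is a forwarding pattern with the following property. For every starting node and every set of failed links, if the run reaches a state located at~$t$, then the routing contains~$t$.
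\end{lemma}

\begin{proof}
We define the behavior of a node $v$ for each in-port. If the in-port is~$\bot$, then $v$ executes its start state. If the in-port has an arrival state at~$v$, then $v$ executes that state. To execute a state, $v$ follows the program until a link has to be used. To take a ride, it sends the packet into the first trail of the ride whose first link has not failed. If there is no such trail, it executes the fallback state.

Now let the in-port lie on a trail of a ride. The in-port determines the ride, the trail, the position on the trail, and whether the packet is moving forward or backward.
\begin{itemize}
\item Suppose the packet moves forward. If the trail ends here, then $v$ executes the target state. Otherwise, $v$ uses the next link of the trail, unless this link has failed. In that case, $v$ returns the packet through the in-port.
\item Suppose the packet moves backward. If the in-port is not the first link of the trail, then $v$ uses the preceding link. Otherwise $v$ is the origin. It sends the packet into the next trail whose first link has not failed, or it executes the fallback state if no such trail remains.
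\end{itemize}
In all other situations, including those in which the program stops or switches forever, the out-port is arbitrary.

These rules use only the in-port and the failed links at~$v$. A packet that meets a failure on a trail returns to the origin over links it has just used. Hence, it reaches the destination if some trail is intact, and it ends up at the origin in the fallback state otherwise. By induction, the routing follows the run until it visits~$t$ or the run ceases to move.
\end{proof}

\section{Lines: Carrying a State Between Nodes}
\label{sec:lines}

Rides need many disjoint trails between prescribed nodes. A \textbf{\textit{line}} of width~$W$ on a sequence $(v_1,\dots,v_N)$ of nodes consists of $W$ trails from $v_i$ to~$v_{i+1}$ for each $i<N$, all of them pairwise link-disjoint. We call these trails \textbf{\textit{lanes}} and each index $i<N$ a \textbf{\textit{segment}}. Any two nodes of a line can be joined by a trail that uses one lane of each segment between them. In this section, we construct a wide line through all nodes of~$G$.

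\subsection{Finding and Using Expanders}

\begin{lemma}\label{lem:decompose}
Let $H$ be a graph with $N$ nodes and $m$ links, where $2m\le2^L$, and let $d>0$. In polynomial time, we can find node-disjoint induced subgraphs of conductance at least $L^{-3}$ and minimum degree at least~$d$ that together contain all but $m/4+dN$ links of~$H$.
\end{lemma}

\begin{proof}
Start with $H$ as the only piece. If a piece has a node of degree less than~$d$ in the piece, delete this node. Otherwise, apply Theorem~\ref{thm:cheeger} to the piece. If the cut found has conductance at most $3L^{-3/2}$, split the piece along this cut. If not, the piece has conductance at least~$L^{-3}$ and is final.

Deleting nodes loses at most $dN$ links. For a split, charge $3L^{-3/2}$ to each end on the side of smaller volume. Whenever an end is charged, the volume of its piece at least halves. So each end is charged at most $L$ times, and the splits lose at most $2m\cdot L\cdot3L^{-3/2}\le m/4$ links.
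\end{proof}

The next lemma is a variant of a theorem of Buci\'c, He, Huang, and Saranurak~\cite{BHHS25}. The proof combines random splitting, as in~\cite{RZ10}, with expander pruning~\cite{SW19}.

\begin{lemma}\label{lem:route}
Let $H$ be a graph of volume at most $2^L$, conductance at least $1/(3L^3)$, and minimum degree at least~$d$. Consider a list of pairs of distinct nodes in which each node occurs at most $\kappa=d/L^{12}$ times. A randomized polynomial-time algorithm very likely joins all pairs by link-disjoint paths.
\end{lemma}

\begin{proof}
We may assume that the list is nonempty, so $d\ge L^{12}$. Distribute the links of $H$ uniformly at random into $L$ parts. Every cut of $H$ has at least $d/(3L^3)$ links. By Corollary~\ref{cor:sample} with $\eta=1/2$, it is very likely that every part has conductance at least $\phi=1/(9L^3)$ and minimum degree at least $d'=d/(2L)$. We show that each part can serve at least half of the pairs that are still unserved. This suffices because there are fewer than $2^L$ pairs.

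Fix a part~$H'$, measure volumes in~$H'$, and let $U$ be its total volume. As long as some unserved pair can be joined by a path of at most $\ell=36L^4$ unused links of~$H'$, serve this pair. Let $x$ be the number of pairs served in this way, and let $Y$ be the set of links used. There are at most $\kappa U/d'$ pairs, so
\[
|Y|\le \ell x\le \ell\kappa U/d'\le \phi^2U/64 .
\]
Let $Z$ be an inclusion-maximal node set such that $\vol(Z)\le U/2$ and at most $\phi\vol(Z)/2$ unused links leave~$Z$. The empty set satisfies both conditions, so $Z$ exists. At least $\phi\vol(Z)$ links leave~$Z$, and hence $\vol(Z)\le2|Y|/\phi\le\phi U/32$.

We claim that every nonempty set $S$ that is disjoint from~$Z$ and has $\vol(S)\le U/2$ sends at least $\phi\vol(S)/2$ unused links to nodes outside $S\cup Z$. If $\vol(S)\le U/4$, then the maximality of $Z$ shows that more than $\phi(\vol(S)+\vol(Z))/2$ unused links leave $S\cup Z$. At most $\phi\vol(Z)/2$ of them leave from~$Z$. If $\vol(S)>U/4$, then at least $\phi\vol(S)$ links leave~$S$. At most $|Y|+\vol(Z)\le\phi U/16\le\phi\vol(S)/4$ of them are used or end in~$Z$. This proves the claim.

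Consider balls in the graph of unused links after deleting~$Z$. By the claim, their volume grows by a factor of at least $1+\phi/2$ in each step until it exceeds~$U/2$. This happens within $2L/\phi=\ell/2$ steps. Any two nodes outside $Z$ are thus joined by a path of at most $\ell$ unused links. So every unserved pair has a node in~$Z$, and the number of unserved pairs is at most
\[
\kappa|Z|\le \frac{\kappa\vol(Z)}{d'}\le\frac{2\kappa\ell x}{\phi d'}\le x .\qedhere
\]
\end{proof}

\subsection{The Main Line}

Declare each link of $G$ \textbf{\textit{spare}} independently with probability~$\eps$. Let $G_1$ be the spanning subgraph formed by the other links. By Corollary~\ref{cor:sample} with $\eta=1/2$, it is very likely that the spare links form an $(\eps k/2)$-link-connected graph and that $G_1$ is $(1-2\eps)k$-link-connected.

\begin{proposition}\label{prop:line}
The spare links contain a line of width $\lfloor k/L^{16}\rfloor$ on some ordering of~$V$.
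\end{proposition}

\begin{proof}
Let $W=\lfloor k/L^{16}\rfloor$ and $k'=\lfloor k/L^3\rfloor$. By Theorem~\ref{thm:trees}, the spare links contain $6Lk'$ link-disjoint spanning trees. We maintain a set $R\subseteq V$, initially~$V$, and work in rounds while $|R|\ge2$. Each round uses $k'$ new trees.

Choose $R'\subseteq R$ of even size with $|R'|\ge|R|-1$. In a tree, any even set of nodes can be paired up by link-disjoint paths. Do so for $R'$ in each of the $k'$ trees, and regard each path as a link. The result is a $k'$-regular graph on~$R'$. Apply Lemma~\ref{lem:decompose} to it with $d=k'/8$. The pieces contain at least half of its links, and hence at least half of the nodes of~$R'$. Each piece has at least two nodes.

Order the nodes of each piece arbitrarily. Since $4W\le d/L^{12}$, Lemma~\ref{lem:route} provides $2W$ paths between every two consecutive nodes, all link-disjoint. They correspond to link-disjoint trails of spare links. Record these pairs of consecutive nodes, and remove all but one node of each piece from~$R$.

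A round removes at least $|R'|/4\ge|R|/6$ nodes, so there are at most $6L$ rounds. The recorded pairs form a tree on~$V$ in which each tree link is realized by $2W$ trails. Order $V$ by a depth-first traversal of this tree. The tree paths between consecutive nodes use each tree link at most twice. Thus, each of these paths can be realized $W$ times by link-disjoint trails.
\end{proof}

We call this line the \textbf{\textit{main line}}.

\section{Preprocessing: Building the Backbone}
\label{sec:pre}

In this section, we turn $G_1$ into a virtual graph whose links will be able to carry messages. We first sort the links of $G_1$ into groups and clusters, then prepare the clusters, and finally show that little connectivity is lost.

\subsection{Cells, Groups, and Clusters}

Let $M$ be the set of unprocessed links, initially all links of~$G_1$. While $|M|\ge s$, we perform the following \textbf{\textit{round}}.

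\begin{enumerate}
\item List the $2|M|$ ends of the links in~$M$ in the order of their nodes on the main line. Cut the list into \textbf{\textit{cells}} of $s$ consecutive ends, the last of which may be shorter. There are at most $3|M|/s$ cells. View $M$ as a graph on the cells, and discard all links with both ends in the same cell.
\item While two cells are joined by at least $g$ links, remove $g$ of these links and call them a \textbf{\textit{group}}.
\item Apply Lemma~\ref{lem:decompose} with $d=s/12$ to what is left. Call the resulting pieces \textbf{\textit{clusters}}. The links that are left and lie in no cluster form the new set~$M$.
\end{enumerate}

The new set $M$ has at most $|M|/4+(s/12)(3|M|/s)=|M|/2$ links. So there are at most $L$ rounds and at most $kn$ cells in total. Fewer than $s$ links are never processed, and we ignore them.

The \textbf{\textit{representative}} $\rep y$ of a cell $y$ is the node of its first end. The \textbf{\textit{span}} of $y$ is the set of segments of the main line between the nodes of its first and its last end. The spans of the cells of one round are disjoint. Consequently,
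\begin{equation}\label{eq:span}
\text{each segment of the main line lies in the spans of at most $L$ cells.}
\end{equation}

A cluster is a graph on cells. It has conductance at least~$L^{-3}$, and any two of its cells are joined by fewer than $g$ links. We write $\deg(y)$ for the degree of a cell in its cluster, so $s/12\le\deg(y)\le s$.

\subsection{Types and Cluster Lines}

In each cluster, declare each link \textbf{\textit{reserved}} independently with probability~$\eps$. Then give each cell an independent and uniformly random \textbf{\textit{type}} in~$[q]$. For a cell $y$ of a cluster and a type~$\tau$, let $A(y,\tau)$ be the set of non-reserved links of the cluster that join $y$ to a cell of type~$\tau$.

\begin{lemma}\label{lem:types}
The following statements hold, up to the failure of very likely events.
\begin{enumerate}
\item[(a)] For every cell $y$ of a cluster and every type $\tau$, we have $|A(y,\tau)|\ge(1-3\eps)\deg(y)/q\ge k/L^{91}$.
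\item[(b)] For every cluster $X$ and every type~$\tau$, there is a line of width $\lfloor k/L^{46}\rfloor$ on the representatives of the cells of $X$ of type~$\tau$. These \textbf{cluster lines} are pairwise link-disjoint and consist of reserved links and lanes of the main line. Together, they use at most $Ls$ lanes of each segment of the main line.
\end{enumerate}
\end{lemma}

\begin{proof}
Every cut of a cluster has at least $s/(12L^3)$ links. By Corollary~\ref{cor:sample}, it is very likely that the reserved fraction of each of its cuts is between $\eps/2$ and~$3\eps/2$. The reserved links of a cluster then form a graph of conductance at least $1/(3L^3)$ and minimum degree at least~$\eps s/24$.

For (a), fix the reserved links. Then $|A(y,\tau)|$ is a sum of independent variables with values in~$[0,g]$, one for each neighbor of~$y$. Its mean is at least $(1-2\eps)\deg(y)/q\ge L^{100}$. By the Chernoff bound, it is below $1-\eps$ times its mean with probability at most $\exp(-\eps^2L^{100}/(2g))$. The second inequality in~(a) follows from $\deg(y)\ge s/12$.

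For (b), order the cells of each type in $X$ arbitrarily. Ask for $\lfloor k/L^{46}\rfloor$ paths between every two consecutive cells of the same type. Each cell occurs in at most $2k/L^{46}\le \eps s/(24L^{12})$ requests. So Lemma~\ref{lem:route} serves all requests with link-disjoint paths of reserved links.

These are paths in a graph on cells. To obtain trails in~$G$, extend each reserved link at both of its ends, along unused lanes of the main line, to the representative of the cell containing that end. A cell has at most $s$ ends, so by~\eqref{eq:span} this uses at most $Ls$ lanes of each segment.
\end{proof}

\subsection{The Backbone}

The \textbf{\textit{backbone}} $B$ is a graph whose nodes are the nodes of~$G$ together with one \textbf{\textit{hub}} for each cluster. We call its links \textbf{\textit{channels}}. There are three kinds.
\begin{itemize}
\item Each group between cells $y$ and $z$ with $\rep y\ne\rep z$ gives a \textbf{\textit{group channel}} between $\rep y$ and~$\rep z$.
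\item Each segment of the main line gives $\lceil Ls/g\rceil$ \textbf{\textit{line channels}} between its two nodes.
\item Let $y$ be a cell of a cluster~$X$, and let $b(y)=\lfloor(1-3\eps)\deg(y)/(qg)\rfloor$. For each type~$\tau$, there are $b(y)$ \textbf{\textit{spokes}} at~$y$ of type~$\tau$. They join $\rep y$ to the hub of~$X$.
\end{itemize}
Each spoke at $y$ of type $\tau$ will receive $g$ links of $A(y,\tau)$. It is important that we choose these links only at the very end, in Section~\ref{sec:overlap}. Note that $B$ has at most $2^L$ nodes and that every cut of~$B$ contains equally many spokes of each type.

\begin{proposition}\label{prop:backbone}
Every cut of $B$ contains at least $(1-7\eps)k/g$ channels.
\end{proposition}

\begin{proof}
A cell $y$ of a cluster has $q\,b(y)\ge(1-4\eps)\deg(y)/g$ spokes. Suppose first that one side of the cut consists of hubs only. Then the cut contains all spokes of some cluster. A cluster has at least $s/(12g)$ cells, so it has at least $(1-4\eps)s^2/(144g^2)\ge k/g$ spokes.

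Now suppose that both sides contain nodes of~$G$. At least $(1-2\eps)k-s\ge(1-3\eps)k$ processed links of~$G_1$ cross the cut. For each of them, consider the cells of the round in which it was processed. Call an end \emph{displaced} if the cut separates its node from the representative of its cell.

Let $x$ be the number of segments of the main line whose two nodes are separated by the cut. The span of a cell with a displaced end contains one of these segments. By~\eqref{eq:span}, at most $xLs$ ends are displaced. On the other hand, the cut contains at least $xLs/g$ line channels.

Consider a processed link that crosses the cut and has no displaced end. Its cells $y$ and $z$ have representatives on different sides, so it was not discarded. If it lies in a group, then the channel of this group is in the cut. Each such channel accounts for at most $g$ links. Otherwise, the link lies in a cluster, and one of $\rep y$ and $\rep z$ is separated from the hub. Charge the link to the corresponding cell, say~$y$. This cell is charged at most $\deg(y)$ times, and all its spokes are in the cut.

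In total, the cut contains at least $(1-4\eps)(1-3\eps)k/g\ge(1-7\eps)k/g$ channels.
\end{proof}

\section{Structural Analysis}
\label{sec:structure}

We next split the backbone into phases and decide which walks the packet tries in each of them. Afterwards, we assign links to the spokes and show that few failures can count twice.

\subsection{Phases}

Let $P$ be the largest multiple of $q$ that is at most $(1-8\eps)k/w$. Since $qw\le\eps k$, we have
\begin{equation}\label{eq:P}
(1-9\eps)k\le Pw\le(1-8\eps)k .
\end{equation}
We call the elements of $[P]$ \textbf{\textit{phases}} and give each type to exactly $P/q$ of them. Independently, each group channel and each line channel chooses a uniformly random phase, and each spoke chooses a uniformly random phase of its own type. Let $B_p$ be the spanning subgraph of~$B$ formed by the channels of phase~$p$.

\begin{lemma}\label{lem:phases}
For each phase $p$, it is very likely that $B_p$ is $r$-link-connected.
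\end{lemma}

\begin{proof}
Consider a cut of $B$ with $x$ channels. A $1/q$ fraction of its spokes have the type of~$p$, and each of them chooses $p$ with probability~$q/P$. Every channel that is not a spoke chooses $p$ with probability~$1/P$. So the cut has expected size $x/P$ in~$B_p$. By Proposition~\ref{prop:backbone} and~\eqref{eq:P}, this is at least $r(1-7\eps)/(1-8\eps)\ge r/(1-\eps)$. Since $\eps^2r\ge30L$, the claim follows from Corollary~\ref{cor:sample} with $\eta=\eps$.
\end{proof}

\subsection{Ranks and Walks}

In the following proposition, property~(a) makes it expensive to block all walks of a node. Property~(b) bounds the number of messages per channel, and property~(c) bounds the traffic that leaves a hub.

\begin{proposition}\label{prop:plan}
Let $H$ be an $r$-link-connected graph with at most $2^L$ nodes, one of which is~$t$. In polynomial time, we can rank the nodes so that $t$ alone has the highest rank, and give each node $v\ne t$ a list of at least $2(1-\eps)r$ walks from $v$ to nodes of higher rank, such that the following hold.
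\begin{enumerate}
\item[(a)] The walks of any one node traverse each link at most twice in total.
\item[(b)] All walks together traverse each link at most $\mu$ times.
\item[(c)] For each node $x\ne t$, all but at most $10r$ links at~$x$ are traversed only as the last step of walks that end in~$x$, if at all.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H^{(2)}$ arise from $H$ by doubling every link. We maintain a $2r$-link-connected graph $K$ with even degrees on the set $R\ni t$ of unranked nodes. The links of $K$ represent link-disjoint trails in~$H^{(2)}$ whose inner nodes are all ranked. Initially, $K=H^{(2)}$. While $|R|\ge2$, we perform the following iteration.

First, we sparsify~$K$. By Theorem~\ref{thm:trees}, it has a $2r$-link-connected spanning subgraph with at most $2r(|R|-1)$ links. Delete cycles from the remaining links of~$K$ until they form a forest, and keep this forest as well. All degrees are still even, and $K$ now has at most $(2r+1)(|R|-1)$ links. Hence, at least half of the nodes in $R\setminus\{t\}$ have degree at most~$10r$.

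Partition these nodes into $5L$ classes so that moving a single node cannot decrease the number of links inside classes. Each of them then has at most $10r/(5L)=2\eps r$ links inside its class. Let $J$ be a largest class, so $|J|\ge(|R|-1)/(10L)$. The nodes in $J$ receive the number of the current iteration as their rank. Each $v\in J$ has at least $2(1-\eps)r$ links in~$K$ to $R\setminus J$. The trails represented by these links, viewed in~$H$, are the walks of~$v$.

Finally, we remove $J$ from~$R$. Unless only $t$ remains, we split off the nodes of $J$ one at a time using Theorem~\ref{thm:split}. Each new link represents the concatenation of two trails, so the invariant is maintained.

Each iteration reduces $|R|-1$ by a factor of at least $1-1/(10L)$. So there are at most $10L^2$ iterations. The walks defined in one iteration come from distinct links of~$K$ and therefore traverse each link of~$H$ at most twice. This proves (a) and~(b).

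For (c), consider the iteration in which $x$ is ranked. A walk from an earlier iteration can contain $x$ only as its last node. The walks from this and all later iterations are concatenations of trails that are present after the sparsification in this iteration. At most $10r$ of these trails contain~$x$, and each of them contains exactly one link at~$x$.
\end{proof}

We apply Proposition~\ref{prop:plan} to every~$B_p$. A spoke is \textbf{\textit{one-way}} if it is traversed only as the last step of walks that end in its hub, and it is \textbf{\textit{two-way}} otherwise. Each hub has at most $10r$ two-way spokes in each phase. By~\eqref{eq:P}, it has at most $10k/g$ two-way spokes in total.

\subsection{Assigning Links to Spokes}
\label{sec:overlap}

For each cell $y$ of a cluster and each type~$\tau$, order $A(y,\tau)$ uniformly at random, independently of everything else. Give the $i$-th block of $g$ links to the $i$-th spoke at~$y$ of type~$\tau$. There are enough links by Lemma~\ref{lem:types}(a).

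A link between cells $y$ and $z$ may now lie in two spokes, one at~$y$ and one at~$z$. In fact, most cluster links do. This is the same double use that limits the arborescence method to $k/2$ failures. Here it is harmless, because no small set of spokes shares many links.

Let $D$ be a set of spokes. A link is \textbf{\textit{exceptional}} for~$D$ if it lies in a spoke of~$D$ and in a second spoke that belongs to~$D$ or is two-way.

\begin{lemma}\label{lem:overlap}
It is very likely that every set $D$ of at most $k/g$ spokes has fewer than $\eps k$ exceptional links.
\end{lemma}

\begin{proof}
Fix $D$. Let $\alpha(y,\tau)$ be the fraction of $A(y,\tau)$ that goes to spokes at~$y$ in~$D$. Let $\beta(y,\tau)$ be the fraction that goes to spokes at~$y$ that are in~$D$ or two-way. These fractions do not depend on the random orders. By Lemma~\ref{lem:types}(a), the sum of all $\alpha(y,\tau)$ is at most~$L^{91}$. Within any one cluster, the sum of all $\beta(y,\tau)$ is at most~$11L^{91}$.

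Consider triples $(e,y,z)$ in which $e$ is a non-reserved cluster link between the cells $y$ and~$z$. Such a triple is \emph{bad} if the spoke of $e$ at~$y$ exists and is in~$D$, and the spoke of $e$ at~$z$ exists and is in~$D$ or two-way. Every exceptional link occurs in a bad triple. Give the triple the weight
\[
\alpha(y,\type(z))\cdot\beta(z,\type(y)).
\]
Two cells of a cluster share fewer than $g$ links. So the total weight of all triples is at most $g\cdot L^{91}\cdot11L^{91}=11L^{185}$.

We claim that triples with pairwise distinct links are all bad with probability at most the product of their weights. The orders of different sets $A(y,\tau)$ are independent, so it suffices to consider one such set. It has $a$ positions, of which $\alpha a$ belong to spokes in~$D$. These are among the $\beta a$ positions that belong to spokes in~$D$ or to two-way spokes. Some given links must land in the former positions, and some other given links must land in the latter. Reveal the positions of these links one by one, starting with those of the first kind. After $i$ successes, the next success has probability at most $(\alpha a-i)/(a-i)\le\alpha$ or $(\beta a-i)/(a-i)\le\beta$, respectively. This proves the claim.

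Let $j=\lceil\eps k\rceil\ge L^{199}$. By the claim, the probability that $D$ has at least $j$ exceptional links is at most
\[
\frac{(11L^{185})^j}{j!}\le\Bigl(\frac{33L^{185}}{j}\Bigr)^j\le2^{-k/L}.
\]
There are fewer than $2^L$ spokes, and hence at most $2^{Lk/g}=2^{k/L^2}$ choices for~$D$. A union bound completes the proof.
\end{proof}

A link of a spoke is \textbf{\textit{banned}} in this spoke if it also lies in a second spoke that is two-way. Given a set of failed links, a link of a group channel or spoke is \textbf{\textit{usable}} for this channel if it has not failed and is not banned in it.

\section{Algorithm}
\label{sec:alg}

We now describe the program. We then show that the lines are wide enough for its rides and that it tolerates almost $k$ failures.

\subsection{The Program}

\paragraph{Running a phase.}
In phase~$p$, every node of $B_p$ has a \textbf{\textit{seat}} in~$G$. A node of $G$ is its own seat. The seat of the hub of a cluster $X$ is the first node of the cluster line of~$X$ for the type of~$p$.

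The program starts in phase~$1$ with the starting node as its \textbf{\textit{owner}}. If the owner is~$t$, the program stops. Otherwise, it tries the walks of the owner in~$B_p$ in order. It follows a walk step by step, moving from seat to seat as described below.
\begin{itemize}
\item If it completes the walk, then the last node of the walk becomes the owner.
\item If a step is \textbf{\textit{blocked}}, then it retraces the previous steps of the walk and tries the next walk.
\item If no walk is left, then the phase \textbf{\textit{gives up}}.
\item If any ride fails, then the phase \textbf{\textit{crashes}}.
\end{itemize}
After giving up or crashing, the program begins phase~$p+1$ with the node of $G$ at which it is located as the owner. This defines the fallback states of all rides. After phase~$P$, the program stops.

There is one state for each phase and owner. For each step of each walk, there is one state in which the program is about to take this step and one in which it is about to retrace it. It remains to describe how a channel is traversed.

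By Proposition~\ref{prop:plan}(b), at most $\mu$ steps use any given channel. Give these steps distinct numbers in~$[\mu]$. Taking a step and retracing it traverse the channel in opposite directions. Therefore, the channel, the direction, and the number together determine the state in which the program has to continue.

\paragraph{Line channels.}
For each number and direction, there is one ride along the corresponding segment of the main line. A step on a line channel is never blocked.

\paragraph{Group channels and two-way spokes.}
Fix an order $e_1,\dots,e_g$ of the links of the channel. Each link has one end on each \emph{side} of the channel. The sides of a group channel are its two cells. For a spoke at~$y$, one side is the cell~$y$. The other is the \emph{hub side}, and its ends lie in cells of the type of the spoke. A traversal with number~$\sigma$ has two parts.

\begin{description}
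\item[Encoding.] Starting from the seat, ride to the near ends of $e_1,e_2,\dots$ in turn, and count the usable links. Cross the $\sigma$-th usable link. If there are fewer than $\sigma$ usable links, then ride back to the seat; the step is blocked. Besides the channel and the direction, the state records~$\sigma$, the current index, and the count.
\item[Decoding.] The arrival state of $e_j$ records the channel, the direction, the index~$j$, and the count zero. Visit the far ends of $e_j,e_{j-1},\dots,e_1$ by rides, and count the usable links. The result is~$\sigma$. Ride to the seat on the far side and continue in the state determined by~$\sigma$. (If the count exceeds $\mu$ or is not the number of a step, the program stops. This never happens in a run.)
\end{description}

Both parts only inspect links at the current node. Retracing a step is never blocked, because it uses the same number~$\sigma$ as taking the step did.

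A ride on a side that is a cell follows the main line within the span of this cell. A ride on the hub side follows the main line to the representative of the cell of its origin, then the cluster line, and then the main line within the cell of its destination. The first or last part is omitted if the ride starts or ends at the seat.

\paragraph{One-way spokes.}
The encoding is as above, except that the program crosses the first usable link. The number of the step is remembered only in case there is no usable link, in which case the step is blocked. After crossing into a cell~$z$, the program rides along the main line to~$\rep z$ and enters a state that depends only on $z$ and the phase. From there, it moves along the cluster line towards the seat, with one ride per segment. These last rides are shared by all one-way spokes of this hub and phase. At the seat, the hub becomes the owner. No decoding is needed, since a one-way spoke is only ever the last step of a walk that ends in the hub.

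\subsection{Analysis}

\begin{lemma}\label{lem:valid}
The description above defines a program.
\end{lemma}

\begin{proof}
We first check that each link has at most one arrival state per direction. A link of a group lies in at most one channel. Now consider a link that lies in two spokes. If one of them is two-way, then the link is banned in the other, so at most one of the two spokes crosses it. If both are one-way, then they cross it in opposite directions. Moreover, the links of channels are neither spare nor reserved, so they lie on no ride.

It remains to show that each ride can be given $w$ lanes of its own for every passage through a segment. Every channel has $O(\mu^2g)=O(L^7)$ states and rides, apart from the shared rides on cluster lines.

Consider a segment of the main line. By~\eqref{eq:span}, it lies in the spans of at most $L$ cells. The rides of a group channel or spoke pass through the segment only if the channel has a link with an end in one of these cells. Each link lies in at most two channels, so there are at most $2Ls$ such channels. Each of their rides passes through the segment at most twice. The segment also has $\lceil Ls/g\rceil$ line channels, and the cluster lines occupy at most $Ls$ of its lanes. Altogether, we need
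\[
O(Ls\cdot L^7\cdot w)=O(k/L^{17})
\]
lanes, and Proposition~\ref{prop:line} provides $\lfloor k/L^{16}\rfloor$.

Consider a segment of a cluster line. It is used by the $P/q$ phases of one type. In each of them, it is used by one shared ride and by the rides of at most $10r$ two-way spokes. By~\eqref{eq:P}, we need
\[
(P/q)\cdot O(rL^7)\cdot w=O(kL^{11}/q)=O(k/L^{47})
\]
lanes, and Lemma~\ref{lem:types}(b) provides $\lfloor k/L^{46}\rfloor$.
\end{proof}

\begin{theorem}\label{thm:resilience}
If fewer than $(1-32\eps)k$ links fail, then the run from every starting node reaches a state located at~$t$.
\end{theorem}

\begin{proof}
Let $F$ be the set of failed links, and suppose that some run never reaches~$t$. Within a phase, each traversal is finite, each owner tries each of its walks at most once, and the rank of the owner increases whenever the owner changes. So every phase ends. Let $P_1$ phases crash and $P_2$ phases give up, where $P_1+P_2=P$.

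If a phase crashes, then each of the $w$ trails of one of its rides contains a failed link. Different phases have different rides, and all trails are link-disjoint. Hence, $F$ contains at least $P_1w$ links that lie on rides.

If phase $p$ gives up, then each walk of its last owner contains a blocked step. There are at least $2(1-\eps)r$ such walks. By Proposition~\ref{prop:plan}(a), the blocked steps involve at least $(1-\eps)r$ different channels of~$B_p$. Select exactly $(1-\eps)r$ of them. Each selected channel is a group channel or a spoke with fewer than $\mu$ usable links. It therefore has at least $g-\mu=(1-20\eps)g$ links that are not usable.

Channels of different phases are different. So there are at least
\[
P_2\,(1-\eps)r\,(1-20\eps)g\ge(1-21\eps)P_2w
\]
pairs consisting of a selected channel and one of its links that is not usable for it. Let $D$ be the set of selected spokes. We have $|D|\le Pr\le k/g$. By Lemma~\ref{lem:overlap}, fewer than $\eps k$ links are exceptional for~$D$, and each of them occurs in at most two pairs.

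Consider any other pair. Its link is not banned in its channel, so the link has failed. It lies in no other selected channel and on no ride. Together with~\eqref{eq:P}, this yields
\[
|F|\ge P_1w+(1-21\eps)P_2w-2\eps k\ge(1-21\eps)(1-9\eps)k-2\eps k\ge(1-32\eps)k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorems~\ref{main:exist} and~\ref{main:algo}]
We count the very likely events. There is one for the spare links, one for each call to Lemma~\ref{lem:route}, one for the reserved links of each cluster, one for each pair of a cell and a type, one for each phase, and one for Lemma~\ref{lem:overlap}. These are fewer than $2^{3L}$ events. Each fails with probability at most $2^{-5L}$, given the outcomes of the earlier steps. So the construction succeeds with probability at least $1-2^{-2L}$.

In this case, Lemma~\ref{lem:compile}, Lemma~\ref{lem:valid}, and Theorem~\ref{thm:resilience} give a forwarding pattern that tolerates every set of fewer than $k-32k/L$ failed links. Since $32k/L\le64k^{199/200}$, this proves Main Theorem~\ref{main:exist}.

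All parameters are at most $k\le|E|$, and every step of the construction runs in polynomial time. The program has polynomially many states and rides, and its action in a state depends on the status of at most one link. By the proof of Lemma~\ref{lem:compile}, a forwarding function is evaluated by looking up the in-port and executing polynomially many states. This proves Main Theorem~\ref{main:algo}.
\end{proof}

\section{Conclusion}

We showed that static local rerouting tolerates $(1-o(1))k$ link failures in every $k$-link-connected graph whose connectivity is a sufficiently large power of~$\log n$, and that suitable rules can be computed efficiently. In this range, the loss of a factor two in the arborescence method is not inherent in the model. The in-port and the failures seen by a node already provide enough memory to retrace unsuccessful attempts.

Two gaps separate this result from the ideal resilience conjecture: the lower-order term, and graphs that are very large compared to their connectivity. A counterexample would have to exploit one of the two.

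\end{document}
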